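\documentclass[11pt]{article}
\usepackage{amssymb,amsfonts,amsthm,amsmath}
\usepackage[a4paper,hmargin=2cm,vmargin={3cm,3cm}]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\La}{\Lambda}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Es}{\mathbf E}
\newcommand{\W}{\mathbb W}
\newcommand{\cW}{\mathcal W}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{{\rm d}}

\title{Correlation decay for the dilute Bose gas:\\
an almost linear bound on the critical temperature}
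\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider bosons in $\R^3$ at density $\rho$, with a repulsive interaction of finite range and scattering length $a$. Hard spheres are included. The interaction is predicted to raise the critical temperature for Bose--Einstein condensation by a relative amount of order $a\rho^{1/3}$. We prove that the increase is at most of order $a\rho^{1/3}|\log(a\rho^{1/3})|^{A}$, where $A$ is an absolute constant. This gives the predicted exponent in the upper bound, and improves the bound of order $(a\rho^{1/3})^{1/2}$ due to Seiringer and Ueltschi~\cite{SU}. We also show that the one-particle density matrix decays exponentially for positive chemical potentials, asymptotically up to the Hartree--Fock threshold. The proof expands the gas around a Gaussian field of small mass and treats large fields separately, as do Chatterjee and Yakir~\cite{CY} for the lattice Higgs model.
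\end{abstract}

\section{Introduction}
This paper is about the effect of a repulsive interaction on the temperature at which a Bose gas condenses. Let $v:\R^3\to[0,\infty]$ be a radial function that vanishes for $|x|>R$. We assume that $v$ is integrable, apart from a possible hard core, that is, a ball around the origin on which $v=\infty$. Its scattering length $a$ is at most $R$, with equality for hard spheres. For a cube $\La\subset\R^3$, the Hamiltonian
\[
H_{N,\La}=-\sum_{i=1}^N\Delta_i+\sum_{i<j}v(x_i-x_j)
\]
acts on symmetric functions on $\La^N$, with Dirichlet boundary conditions. Let $\gamma_{N,\La}$ be the one-particle density matrix of the canonical Gibbs state at temperature $T=1/\beta$, normalized to have trace $N$. We say that there is \emph{condensation} at $(\rho,T)$ if $\limsup\|\gamma_{N,\La}\|/N>0$ along some sequence with $|\La|\to\infty$ and $N/|\La|\to\rho$. The \emph{critical temperature} $T_c(\rho)$ is the supremum of such $T$, with $\sup\emptyset=0$. For the ideal gas, the critical temperature and the critical density are
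\[
T_0(\rho)=4\pi\big(\rho/\zeta(3/2)\big)^{2/3},\qquad \rho_c(\beta)=\zeta(3/2)\,(4\pi\beta)^{-3/2}.
\]
The accepted prediction for a dilute gas~\cite{AM,Baym,KPS} is
\begin{equation}\label{eq:prediction}
T_c(\rho)/T_0(\rho)-1\approx 1.3\,a\rho^{1/3}.
\end{equation}

\subsection{Main result}
We prove an upper bound of the order~\eqref{eq:prediction}, up to a power of the logarithm.

\begin{theorem}\label{thm:main}
There are absolute constants $A,\delta_0>0$ such that, whenever $\delta=R\rho^{1/3}\le\delta_0$,
\[
T_c(\rho)\le T_0(\rho)\Big(1+\delta\log^A(1/\delta)\Big).
\]
\end{theorem}

Theorem~\ref{thm:main} comes from a mass gap in the grand canonical ensemble. Let $\gamma_{\mu,\La}(x,y)$ be the one-particle density matrix at chemical potential $\mu$, and let $\rho_{\mu,\La}=|\La|^{-1}\int_\La\gamma_{\mu,\La}(x,x)\,\dd x$.

\begin{theorem}\label{thm:gap}
There are absolute constants $A_0,C,\eps_0>0$ with the following property. Suppose that $\eps=R/\sqrt\beta\le\eps_0$ and $\eps\log^{A_0}(1/\eps)\le m\le1$. Then there exists $\mu_m$ such that:
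\begin{enumerate}
\item[\rm(i)] for all $\mu\le\mu_m$ and all cubes $\La$, the grand canonical state exists and
\[
0\le\gamma_{\mu,\La}(x,y)\le C\beta^{-3/2}\exp\Big(-\frac{m|x-y|}{4\sqrt\beta}\Big);
\]
\item[\rm(ii)] $\displaystyle\liminf_{|\La|\to\infty}\rho_{\mu_m,\La}\ge(1-Cm)\rho_c(\beta)$;
\item[\rm(iii)] $\big|\mu_m-16\pi a\rho_c(\beta)+m^2/\beta\big|\le\eps^{11/10}/\beta$.
\end{enumerate}
\end{theorem}

In particular, for a fixed $v$ with $a>0$ and $\beta\to\infty$, there is exponential decay for all $\mu\le(1-o(1))\,16\pi a\rho_c(\beta)$. This is where Hartree--Fock theory places the transition, so the constant $16\pi$ is expected to be optimal.

\subsection{Related works}
The exponent in~\eqref{eq:prediction} was disputed in the physics literature for a long time; see~\cite{SU} for an account. For instance, Huang~\cite{Huang} predicted an increase of order $(a\rho^{1/3})^{1/2}$. Baym, Blaizot, Holzmann, Lalo\"e and Vautherin~\cite{Baym} argued for the linear law, and its coefficient was computed numerically in~\cite{AM,KPS}.

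To our knowledge, the best rigorous upper bound so far is that of Seiringer and Ueltschi~\cite{SU}. They proved exponential decay of the density matrix in the dilute regime when
\[
T/T_0-1>5.09\,(a\rho^{1/3})^{1/2}.
\]
They observe that for $\mu<0$ the density matrix is dominated by that of the ideal gas, and they bound the density at $\mu=0$ from below. The square root is intrinsic to this method, because at $\mu=0$ the interaction is expected to generate a mass of order $\sqrt\eps$. To do better one must work at $\mu>0$, where the ideal gas does not exist. Theorem~\ref{thm:gap} does so, and Theorem~\ref{thm:main} rules out an increase of order $(a\rho^{1/3})^\alpha$ for every $\alpha<1$.

A linear shift was obtained for the Bogoliubov free energy functional by Napi\'orkowski, Reuvers and Solovej~\cite{NRS}. That functional is a variational approximation to the model considered here. Deuchert and Seiringer~\cite{DS} determined the critical temperature to leading order in the Gross--Pitaevskii limit, in which the size of the box is tied to the scattering length.

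The idea of comparing with a massive Gaussian field is taken from Chatterjee and Yakir~\cite{CY}, who build on~\cite{BBIJ,GJS}. They prove a mass gap for the U(1) lattice Higgs model at arbitrarily small mass. To do so, they view the model as a perturbation of a massive Gaussian field, work on blocks adapted to its correlation length, expand by interpolation, and set aside the regions where the field is large. The last three steps have loose analogues in our proof. In our problem, however, the mass is absent from the Hamiltonian and has to be extracted from the interaction. Also, we stop the interpolation at first order and control the remainder by a continuity argument, in the spirit of Brydges, Fr\"ohlich and Sokal~\cite{BFS}, rather than sum a full cluster expansion.

Several other tools are borrowed. The loop representation is Ginibre's~\cite{Ginibre}. The idea of closing a recursion for a repulsive gas over a class of reduced activities appears in the work of Michelen and Perkins~\cite{MP}. Lemma~\ref{lem:local} is a relative of the Lov\'asz local lemma~\cite{EL} and of Suen's inequality~\cite{Suen}. The dyadic splitting in Lemma~\ref{lem:F} is standard for self-intersections of random walks; see~\cite{LeGall}.

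\subsection{Rough idea of the proof}
Take $\beta=1$. The density matrix is a sum over Brownian paths of integer duration $k$, weighted by $e^{\mu k}$ and moving through a gas of Brownian loops. A path is penalized for colliding with the loops and with itself. Near the critical density these penalties have mean rates $\kappa_1$ and $\kappa_2$, both of order $\eps$. We set $\mu=\kappa_1+\kappa_2-m^2$ and compare the gas with the free Bose field of mass $m$, that is, the Gaussian field with covariance
\begin{equation}\label{eq:gaussian}
\big(e^{-\Delta+m^2}-1\big)^{-1}=\sum_{k\ge1}e^{-m^2k}e^{k\Delta}.
\end{equation}
We cut paths into blocks of duration $m^{-2}$. On one block the penalty is of order $\eps m^{-2}$, which can be very large. Its fluctuations are only of order $\eps/m$, up to logarithms, so the comparison is reasonable for $m\gg\eps$.

To decouple the blocks, we regard the earlier blocks as an obstacle for the later ones, and we prove estimates that are uniform over obstacles. The difficulty is that an obstacle can help a path, because it removes loops that would otherwise penalize it. However, loops and paths are made of the same Brownian pieces, so an obstacle that removes loops also kills the path. Lemma~\ref{lem:obstacle} shows that this loss outweighs the gain.

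The argument then closes on itself. An upper bound on the density of loops limits the penalty paid by each loop, and so gives a lower bound on their density. This forces a penalty on every path, which improves the upper bound we started from.

\begin{remark}
We do not remove the logarithm from Theorem~\ref{thm:main}, and we prove no lower bound on $T_c$. The small parameter is defined by the range $R$, so in terms of $a\rho^{1/3}$ the constants depend on $R/a$.
\end{remark}

\subsection{Notation and path terminology}
By scaling, we assume from now on that $\beta=1$, so that $R=\eps$. Let $p_t(x)=(4\pi t)^{-3/2}e^{-|x|^2/4t}$, so that $\rho_c=\sum_{n\ge1}p_n(0)$. We put
\[
L=\log(1/\eps),\qquad \eps L^{A_0}\le m\le1,\qquad K=\lfloor m^{-2}\rfloor.
\]
The letters $C,c$ denote positive absolute constants, also when they occur as exponents, and their values vary. They never depend on $A_0$. We choose $A_0$ after them and $\eps_0$ last. Thus $\eps L^C\le m/2$, and $\eps L^C\sqrt K$ is as small as we wish.

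Brownian motion has generator $\Delta$, and $\E_x$ is its expectation when started at $x$. The measure $\W^k_{x,y}$ is the Wiener measure on paths from $x$ to $y$ of duration $k$. It has mass $p_k(x-y)$, and $\E^k_{x,y}$ is the normalized expectation. A \emph{strand} is a continuous map $s:[0,1]\to\R^3$. We identify a path $\omega$ of duration $k$ with its strands $s_i(t)=\omega(i-1+t)$, $1\le i\le k$. Its \emph{skeleton} is the sequence $x_i=\omega(i)$, $0\le i\le k$. We write $\Es$ for expectation given the skeleton. Under $\Es$ the strands are independent Brownian bridges.

The measure $\int\dd z\,\W^n_{z,z}$ on loops is invariant under cyclic shifts of the strands. We also use the following elementary fact.
\begin{equation}\label{eq:halves}
\parbox{0.85\textwidth}{Under $\E^n_{z,z}$, an initial segment, or a reversed final segment, of duration at most $2n/3$ has density at most $3^{3/2}$ with respect to Brownian motion started at $z$.}
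\end{equation}

\section{Setting up the loop expansion}
In this section we represent the gas in terms of loops, derive the interpolation formula, and choose the chemical potential.

\subsection{Loops and obstacles}
For two strands let $u(s,s')=1-\exp\big(-\int_0^1v(s(t)-s'(t))\,\dd t\big)$. For a finite family $\omega$ of strands and a function $\ph$ on strands, set
\[
\ph(\omega)=\prod_{s\in\omega}\ph(s),\qquad
\Pi(\omega)=\prod_{\{s,s'\}\subset\omega}\big(1-u(s,s')\big),\qquad
\ph^\omega(s')=\ph(s')\prod_{s\in\omega}\big(1-u(s,s')\big).
\]

\begin{definition}\label{def:obstacle}
An \emph{obstacle} is a measurable function $\ph$ from strands to $[0,1]$, vanishing on strands that leave $\La$, such that
\[
\ph'\ph''\le\ph\le\min(\ph',\ph'')
\]
for some $[0,1]$-valued functions $\ph'$ of $s|_{[0,1/2]}$ and $\ph''$ of $s|_{[1/2,1]}$.
\end{definition}

The indicator $\one_\La$ of staying in $\La$ is an obstacle. If $\ph$ is an obstacle and $t\in[0,1]$, then so are $t\ph$ and $\ph\cdot(1-tu(s,\cdot))$. For the latter, split the time integral to write $1-u=(1-u')(1-u'')$. Then $u\ge\max(u',u'')$ and $(1-tu')(1-tu'')\le1-tu$.

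For a cutoff $n_*\le\infty$ on the duration of loops, define
\[
\nu=\sum_{1\le n\le n_*}\frac{e^{\mu n}}n\int\dd z\,\W^n_{z,z},\qquad
\Xi(\ph)=\sum_{r\ge0}\frac1{r!}\int\ph(\omega)\Pi(\omega)\prod_{i=1}^r\nu(\dd\omega_i),
\]
where $\omega=\omega_1\cup\dots\cup\omega_r$. The function $\Xi$ is increasing in $\ph$, and it is finite if $n_*<\infty$. When it is finite we set
\[
\Theta_\ph(\omega)=\frac{\Xi(\ph^\omega)}{\Xi(\ph)},\qquad
\cW_\ph(\omega)=\ph(\omega)\Pi(\omega)\Theta_\ph(\omega),\qquad
G^k_\ph(x,y)=e^{\mu k}\int\cW_\ph\,\dd\W^k_{x,y}.
\]
All three factors of $\cW_\ph$ lie in $[0,1]$ and decrease when strands are added. Moreover,
\begin{equation}\label{eq:chain}
\cW_\ph(\omega\cup\omega')=\cW_\ph(\omega)\,\cW_{\ph^\omega}(\omega').
\end{equation}

Ginibre's representation~\cite{Ginibre} (see also~\cite{SU}) states that, for $n_*=\infty$, the grand canonical partition function is $\Xi(\one_\La)$ and the $r$-particle density matrix is
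\begin{equation}\label{eq:ginibre}
\gamma^{(r)}_{\mu,\La}(\mathbf x,\mathbf y)=\sum_{\pi\in S_r}\ \sum_{k_1,\dots,k_r\ge1}\int\cW_{\one_\La}(\omega_1\cup\dots\cup\omega_r)\prod_{i=1}^re^{\mu k_i}\,\W^{k_i}_{x_i,y_{\pi(i)}}(\dd\omega_i).
\end{equation}
Lowering $\mu$ to $\mu'$ has the same effect as replacing $\one_\La$ by the obstacle $e^{\mu'-\mu}\one_\La$.

\subsection{The interpolation formula}
For a nonnegative function $f$ on strands, let
\begin{align*}
\cN_\ph(f)&=\sum_{1\le n\le n_*}e^{\mu n}\int\dd z\int f(s_1)\prod_{l=2}^n\ph(s_l)\;\Pi(\omega)\Theta_\ph(\omega)\,\W^n_{z,z}(\dd\omega),\\
\cM(f)&=\sum_{n\ge1}\int\dd z\int f(s_1)\,\W^n_{z,z}(\dd\omega).
\end{align*}
Thus $\cN_\ph$ is the density of strands in the interacting gas, with the factor $\ph(s_1)$ left out, and $\cM$ is the density of strands in the critical ideal gas.

\begin{claim}\label{claim:interpolation}
Let $n_*<\infty$, let $\omega=(s_1,\dots,s_k)$ be any family of strands, and put
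$\ph_{i,t}=\ph^{\{s_1,\dots,s_{i-1}\}}\cdot(1-tu(s_i,\cdot))$. Then
\[
-\log\Theta_\ph(\omega)=\sum_{i=1}^k\int_0^1\cN_{\ph_{i,t}}\big(\ph_{i,0}\,u(s_i,\cdot)\big)\,\dd t.
\]
\end{claim}
\begin{proof}
Differentiate the series for $\Xi(\ph_{i,t})$ in $t$. The derivative falls on one strand of one loop. The choice of the loop turns $1/r!$ into $1/(r-1)!$, and by cyclic invariance the choice of the strand cancels $1/n$. Hence $\partial_t\log\Xi(\ph_{i,t})=-\cN_{\ph_{i,t}}(\ph_{i,0}u(s_i,\cdot))$. Integrate over $t$ and sum over $i$.
\end{proof}

\subsection{Regular strands and the choice of $\mu$}
Call a strand \emph{regular} if $|s(t)-s(t')|\le L\max(|t-t'|^{1/2},\eps)$ for all $t,t'$. Let $\chi(s)$ be the indicator of this event, and set
\[
w(s,s')=\chi(s)\chi(s')u(s,s').
\]
By a union bound over a time grid of mesh $\eps^2$, a given strand of a Brownian motion or of a Brownian loop is irregular with probability at most $C\eps^{-4}e^{-cL^2}\le\eps^{10}$. Put
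\[
g(x)=L^5|x|^{-1}\one_{\{|x|\le3L\}},\qquad\text{so that}\quad\|g\|_1+\|g\|_2\le L^C.
\]

\begin{claim}\label{claim:collision}
Let $s$ be a fixed strand and $s'$ a Brownian bridge from $x$ to $y$ in unit time. Then
\[
\E\,w(s,s')\le\eps\big[g(s(0)-x)+g(s(1)-y)\big].
\]
Also, $w(s,s')=0$ unless $|s(t)-s'(t)|\le3L$ for all $t$.
\end{claim}
\begin{proof}
If $w\ne0$, both strands are regular and $|s(t)-s'(t)|\le\eps$ for some $t$. This gives the second assertion. Suppose that $t\le1/2$, choose $n\ge1$ with $(n-1)\eps^2\le t\le n\eps^2$, and let $r=|s(0)-x|$. By regularity, $|s(n\eps^2)-s'(n\eps^2)|\le3L\eps$ and $r\le3L\eps\sqrt n$. The density of $s'(n\eps^2)$ is at most $C(n\eps^2)^{-3/2}$. So this case has probability at most
\[
CL^3\sum_{n\ge\max(1,(r/3L\eps)^2)}n^{-3/2}\le CL^4\eps/r.
\]
The case $t\ge1/2$ is symmetric.
\end{proof}

Let $\sigma(s)=\cM(w(s,\cdot))$. This function is translation invariant, and by Claim~\ref{claim:collision},
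\[
0\le\sigma\le b:=2\rho_c\,\eps\|g\|_1\le\eps L^C.
\]
We now define
\begin{equation}\label{eq:mu}
\kappa_1=\E_0\,\sigma(s_1),\qquad\kappa_2=\sum_{n\ge1}\E_0\,w(s_1,s_{1+n}),\qquad\mu_m=\kappa_1+\kappa_2-m^2.
\end{equation}
The $n$th term of $\kappa_2$ is at most $\eps L^Cn^{-3/2}$, so $\kappa_1+\kappa_2\le\eps L^C$. Unless stated otherwise, $\mu=\mu_m$ in what follows.

\section{Comparison with the massive Gaussian field}
\subsection{A bound that is uniform over obstacles}
The next theorem compares the interacting gas with the covariance~\eqref{eq:gaussian}, term by term. Its proof occupies Sections~\ref{sec:breakdown}--\ref{sec:large}.

\begin{theorem}\label{thm:uniform}
Let $n_*=\infty$. Then $\Xi(\one_\La)<\infty$, and for every obstacle $\ph$ and every $k\ge1$,
\begin{equation}\label{eq:allk}
G^k_\ph(x,y)\le Ce^{-m^2k/4}p_{2k}(x-y).
\end{equation}
Moreover, $\sum_{k\le K}G^k_{\one_\La}(z,z)\ge\rho_c-Cm$ whenever the distance from $z$ to $\La^c$ exceeds a number depending only on $m$.
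\end{theorem}

The constant in~\eqref{eq:mu} is identified in Section~\ref{sec:HF}, where we prove the following lemma. It is needed only for part (iii) of Theorem~\ref{thm:gap}.

\begin{lemma}\label{lem:HF}
For $i=1,2$ we have $|\kappa_i-8\pi a\rho_c|\le\eps^{9/8}L^C$.
\end{lemma}

\subsection{Proof of the main results}
\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Let $\mathsf k(x)=C\sum_{k\ge1}e^{-m^2k/4}p_{2k}(x)$. In~\eqref{eq:ginibre}, integrate out the paths one at a time using~\eqref{eq:chain} and~\eqref{eq:allk}. For every $\mu\le\mu_m$ this gives
\begin{equation}\label{eq:permanent}
0\le\gamma^{(r)}_{\mu,\La}(\mathbf x,\mathbf y)\le\sum_{\pi\in S_r}\prod_{i=1}^r\mathsf k(x_i-y_{\pi(i)}).
\end{equation}
Since $m^2k/4+|x|^2/8k\ge m|x|/4$, the case $r=1$ gives (i). Part (ii) follows from the last assertion of Theorem~\ref{thm:uniform}, and (iii) follows from Lemma~\ref{lem:HF}.
\end{proof}

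To pass to the canonical ensemble we use the existence of the free energy~\cite[Section~3.5]{Ruelle}, in the following form. If $Z_{N,\La}=\operatorname{Tr}e^{-H_{N,\La}}$, there is a continuous convex function $\mathsf f$ on $[0,R^{-3}]$ such that $-|\La|^{-1}\log Z_{N,\La}\to\mathsf f(\rho)$ whenever $|\La|\to\infty$ and $N/|\La|\to\rho\in[0,R^{-3}]$. In particular, the convergence is uniform on this interval.

\begin{claim}\label{claim:canonical}
Let $0<\rho<R^{-3}$, and let $\mu$ be a subgradient of $\mathsf f$ at $\rho$. Suppose that~\eqref{eq:permanent} holds for all $r$ and $\La$, with an integrable $\mathsf k$ such that $2\|\mathsf k\|_\infty\le R^{-3}$. Then there is no condensation at density $\rho$.
\end{claim}
\begin{proof}
Let $N/|\La|\to\rho$. The mean particle number in the grand canonical state is at most $\|\mathsf k\|_\infty|\La|$. By Markov's inequality and the choice of $\mu$,
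\[
\Xi(\one_\La)\le2\sum_{N'\le R^{-3}|\La|}e^{\mu N'}Z_{N',\La}\le e^{o(|\La|)}e^{\mu N}Z_{N,\La}.
\]
So the sector with $N$ particles has probability $e^{-o(|\La|)}$.

Let $\mathsf n$ be the occupation number of a unit vector in $L^2(\La)$. By~\eqref{eq:permanent} and Young's inequality, its $r$th factorial moment in the grand canonical state is at most $r!\,\|\mathsf k\|_1^r$. With $t=1/(2\|\mathsf k\|_1)$, the expectation of $(1+t)^{\mathsf n}$ is therefore at most $2$. In the canonical state it is at most $e^{o(|\La|)}$. By Jensen's inequality the canonical expectation of $\mathsf n$ is $o(|\La|)$, uniformly in the unit vector.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $A=A_0+1$ and $T>T_0(1+\delta\log^A(1/\delta))$. Rescale so that $\beta=1$, and let $\mu$ be a subgradient of $\mathsf f$ at $\rho$. Note that $\rho/\rho_c=(T_0/T)^{3/2}$ and $\rho=(\delta/\eps)^3$.

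Suppose first that $\eps\le\eps_0$, and take $m=\eps L^{A_0}$. For any prescribed constant $C'$ we have $\rho\le(1-C'm)\rho_c$, provided that $\eps_0$ and $\delta_0$ are small. Indeed, if $T\le2T_0$ then $\eps$ and $\delta$ are comparable, and otherwise $\rho\le\rho_c/2$.

We claim that $\mu\le\mu_m$. If not, $\rho'\mapsto\mu_m\rho'-\mathsf f(\rho')$ is strictly decreasing for $\rho'\ge\rho$. Let $\hat N$ be the particle number in the grand canonical state at $\mu_m$. For every $\rho'>\rho$, the event $\rho'\le\hat N/|\La|\le1/\eps$ then has probability tending to zero. By~\eqref{eq:permanent}, the second moment of $\hat N/|\La|$ is at most $C$, so values above $1/\eps$ contribute at most $C\eps$ to its mean. Hence $\limsup\rho_{\mu_m,\La}\le\rho+C\eps$. For $C'$ large, this contradicts Theorem~\ref{thm:gap}(ii). Thus $\mu\le\mu_m$, and Claim~\ref{claim:canonical} applies.

Suppose now that $\eps>\eps_0$, so that $\rho\le(\delta_0/\eps_0)^3$ is as small as we wish. Comparison with the ideal gas gives $\mathsf f(\rho)\ge\rho(\log\rho-C)$. Placing one particle in each of a family of Dirichlet cubes, separated by corridors of width $R$, gives $\mathsf f(2\rho)\le2\rho(\log\rho+C)$. By convexity, $\mu\le\log\rho+C\le-1$. Since $\cW_\ph\le1$, the bound~\eqref{eq:permanent} holds with $\mathsf k=\sum_ke^{\mu k}p_k$, and $\|\mathsf k\|_\infty\le C\rho\le R^{-3}/2$. Again Claim~\ref{claim:canonical} applies.
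\end{proof}

\section{Breakdown of the proof of Theorem~\ref{thm:uniform}}\label{sec:breakdown}
We reduce Theorem~\ref{thm:uniform} to two estimates on a single block. From now on $K\le n_*<\infty$, except in the last step of this section.

\subsection{Control on loops and on open paths}
\begin{definition}\label{def:tame}
An obstacle $\ph$ is \emph{tame} if
\[
\cN_\psi(u(s,\cdot))\le\sigma(s)+m^2
\]
for all obstacles $\psi\le\ph$ and all regular strands $s$.
\end{definition}
An obstacle below a tame one is tame. We measure the loss of loops at $z$ caused by $\psi$ through
\[
D_\psi(z)=\sum_{n\le K}p_n(0)\,\E^n_{z,z}\Big[1\wedge\sum_{l=1}^nd_l\Big],\qquad d_l=\Es\big[\chi(s_l)(1-\psi(s_l))\big].
\]
The first estimate, proved in Section~\ref{sec:lower}, says that this is essentially the only loss.

\begin{lemma}\label{lem:lower}
Let $\psi$ be tame. For every strand $s$ and every measurable $0\le f\le w(s,\cdot)$,
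\[
\cN_\psi(f)\ge\cM(f)-\eps L^Cm-C\eps\big[(g*D_\psi)(s(0))+(g*D_\psi)(s(1))\big].
\]
Also, $\sum_{n\le K}G^n_\psi(z,z)\ge\rho_c-Cm-CD_\psi(z)$ for every $z$.
\end{lemma}

The second estimate is deduced from the first in Section~\ref{sec:large}.

\begin{lemma}\label{lem:upper}
Let $\ph$ be tame and $1\le k\le K$. Then, with $\theta_k=\eps L^C\sqrt k$,
\[
G^k_\ph(x,y)\le p_k(x-y)\exp\Big(-\frac{m^2k}2+\theta_k\Big(1+\frac{|x-y|^2}k\Big)\Big).
\]
\end{lemma}

\subsection{Closing the argument}
\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
\emph{Step 1: \eqref{eq:allk} holds for tame $\ph$.} Let $\theta=\theta_K$, which is small. Lemma~\ref{lem:upper} gives $G^k_\psi\le e^{-m^2k/2+C\theta}p_{k/(1-4\theta)}$ for $k\le K$ and all $\psi\le\ph$. Cut a path of any duration $k$ into $\lceil k/K\rceil$ blocks of duration at most $K$. Using~\eqref{eq:chain}, integrate the blocks out, starting from the last one. Since $m^2K\ge1/2$, we get
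\[
G^k_\ph(x,y)\le e^{-m^2k/2+C\theta\lceil k/K\rceil}p_{k/(1-4\theta)}(x-y)\le Ce^{-m^2k/4}p_{2k}(x-y).
\]

\emph{Step 2: tameness improves itself.} We show that for tame $\ph$ and regular $s$,
\begin{equation}\label{eq:improved}
\cN_\ph(u(s,\cdot))\le\sigma(s)+m^2/2.
\end{equation}
Deleting the first strand from $\Pi$ and $\Theta_\ph$ gives
\begin{equation}\label{eq:Nupper}
e^{-\mu}\cN_\ph(f)\le\int\dd z\int f\,\dd\W^1_{z,z}+\iint\dd x\,\dd y\sum_{k\ge1}G^k_\ph(y,x)\int f\,\dd\W^1_{x,y}.
\end{equation}
If $G^k_\ph$ is replaced by $p_k$, the right-hand side becomes $\cM(f)$. By Lemma~\ref{lem:upper} and Step 1,
\[
\sum_{k\ge1}\big(G^k_\ph(y,x)-p_k(x-y)\big)_+\le Ce^{|x-y|^2/8}\Big(\sum_{k\le K}\frac{\theta_k}{k^{3/2}}+\sum_{k>K}\frac1{k^{3/2}}\Big)\le Cm\,e^{|x-y|^2/8}.
\]
So for $f=w(s,\cdot)$, Claim~\ref{claim:collision} bounds the right-hand side of~\eqref{eq:Nupper} by $\sigma(s)+\eps L^Cm$.

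Next take $f=(1-\chi)u(s,\cdot)$. Then $f(s')=0$ unless $|s'(0)-s(0)|\le2L+\operatorname{diam}s'$. As $\sum_kG^k_\ph\le C$, the right-hand side of~\eqref{eq:Nupper} is bounded by two terms of the form $C\E[(L+\operatorname{diam}s')^3(1-\chi(s'))]$, one for a Brownian loop and one for a Brownian motion. By Cauchy--Schwarz their sum is at most $\eps^4$. Since $e^\mu\le1+\eps L^C$, we obtain $\cN_\ph(u(s,\cdot))\le\sigma(s)+\eps L^Cm$, and~\eqref{eq:improved} follows.

\emph{Step 3: every obstacle is tame.} For $\ph=0$, only $n=1$ contributes to $\cN_\ph$. Thus $\cN_0(u(s,\cdot))\le e^\mu(\sigma(s)+\eps^4)\le\sigma(s)+m^2$, and $0$ is tame.

For fixed $\La$ and $n_*$, the function $\Xi\ge1$ is bounded and Lipschitz in $\ph$ for the supremum norm. Also $\cM(u(s,\cdot))\le CL^3$ for regular $s$. Hence $\ph\mapsto\cN_\ph(u(s,\cdot))$ is Lipschitz, uniformly in regular $s$. Choose $\tau>0$ so that it varies by at most $m^2/2$ over distances at most $\tau$.

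Suppose that all obstacles bounded by $t$ are tame, and let $\psi\le t+\tau$ be an obstacle. Then $t\psi/(t+\tau)$ satisfies~\eqref{eq:improved} and is within $\tau$ of $\psi$. So $\cN_\psi(u(s,\cdot))\le\sigma(s)+m^2$. Thus all obstacles bounded by $t+\tau$ are tame, and finitely many such steps reach $t\ge1$.

\emph{Step 4: removing the cutoff.} Differentiating as in Claim~\ref{claim:interpolation} and using~\eqref{eq:Nupper}, we find
\[
\log\Xi(\one_\La)=\int_0^1\cN_{t\one_\La}(\one_\La)\,\dd t\le C|\La|,
\]
uniformly in $n_*$. As $n_*\to\infty$, each $\Xi(\ph)$ increases to a finite limit, and each $G^k_\ph$ converges by dominated convergence. Therefore~\eqref{eq:allk} and the second assertion of Lemma~\ref{lem:lower} remain valid for $n_*=\infty$. Finally, $D_{\one_\La}(z)\le m$ once $z$ is far enough from $\La^c$ in terms of $m$.
\end{proof}

\section{Dealing with the collisions}
For hard spheres, $u$ takes only the values $0$ and $1$, so it is small only on average. In this section we average over the strands with the skeleton held fixed, and then estimate the resulting function of the skeleton.

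\subsection{Expansion around independent strands}
\begin{lemma}\label{lem:local}
There is an absolute constant $C_0\ge50$ with the following property. Let $(s_i)_{i\in I}$ be a finite independent family. Let $f_i\in[0,1]$ be a function of $s_i$, and let $w_{ij}=w_{ji}\in[0,1]$ and $y_{ij}=y_{ji}\ge0$ be functions of $(s_i,s_j)$. Assume that for all $i$,
\[
\E f_i\ge\frac12,\qquad\sum_{j\ne i}\sup\E[w_{ij}\mid s_i]\le\eta_i\le\frac1{200},\qquad\sum_{j\ne i}\sup y_{ij}\le1.
\]
Let $Z=\E\prod_if_i\prod_{i<j}(1-w_{ij})e^{y_{ij}}$, and let $\langle\cdot\rangle$ be the probability measure defined by this weight.
\begin{enumerate}
\item[\rm(a)] Under $\langle\cdot\rangle$, any one or two of the variables have density at most $C_0$ with respect to their original law. If $y=0$, the density of $s_i$ is at least $(1-12\eta_i)f_i$.
\item[\rm(b)] With $e_i=1-\E f_i$,
\[
\Big|\log Z-\sum_i\log\E f_i+\sum_{i<j}\E w_{ij}\Big|\le C_0\sum_i\eta_i(\eta_i+e_i)+C_0\sum_{i<j}\E y_{ij}.
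\]
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\langle\cdot\rangle_i$ and $\langle\cdot\rangle_{ij}$ for the systems with the indicated indices deleted. We first show, by induction on $|I|$, that each $s_i$ has density at most $12$. Its density is proportional to
\[
f_i\,\Big\langle\prod_{j\ne i}(1-w_{ij})e^{y_{ij}}\Big\rangle_i.
\]
By the induction hypothesis, this lies between $(1-12\eta_i)f_i$ and $e$. Its mean is at least $1/4$, which closes the induction. If $y=0$ its mean is at most $1$, which gives the lower bound in (a). In the same way, the density of $(s_i,s_j)$ is proportional to a function between $f_if_j-w_{ij}-12(\eta_i+\eta_j)$ and $e^2$. Its mean is at least $1/8$. This proves (a).

For (b), first replace $y$ by $ty$, $t\in[0,1]$. Then $\partial_t\log Z=\sum_{i<j}\langle y_{ij}\rangle$, which is bounded by (a). We may thus take $y=0$. Now replace $w$ by $tw$. We have
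\[
-\partial_t\log Z=\sum_{i<j}\frac{\E[w_{ij}B_{ij}]}{\E[(1-tw_{ij})B_{ij}]},\qquad
B_{ij}=f_if_j\Big\langle\prod_{l\ne i,j}(1-tw_{il})(1-tw_{jl})\Big\rangle_{ij}.
\]
Here $0\le1-B_{ij}\le(1-f_i)+(1-f_j)+12(\eta_i+\eta_j)$. The denominator lies in $[1/8,1]$ and is at least $1-e_i-e_j-13(\eta_i+\eta_j)$. So each ratio differs from $\E w_{ij}$ by at most
\[
\E\big[w_{ij}(2-f_i-f_j)\big]+C(e_i+e_j+\eta_i+\eta_j)\,\E w_{ij}.
\]
The sum of these errors is at most $C\sum_i\eta_i(\eta_i+e_i)$. Integration over $t$ finishes the proof.
\end{proof}

\subsection{Estimates on the skeleton}
For a path with strands $s_1,\dots,s_n$ and skeleton $x_0,\dots,x_n$, set
\begin{gather*}
\bar\sigma_i=\Es\,\sigma(s_i),\qquad\bar w_{ij}=\Es\,w(s_i,s_j),\qquad J=\sum_{i<j}\bar w_{ij},\\
\eta_{ij}=\eps\big[g(x_{i-1}-x_{j-1})+g(x_i-x_j)\big],\qquad\eta_i=\sum_{j\ne i}\eta_{ij}.
\end{gather*}
Claim~\ref{claim:collision} says that $\Es[w(s_i,s_j)\mid s_i]\le\eta_{ij}$.

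Lemma~\ref{lem:local} cannot be used where $\eta_i$ is large. For upper bounds we will therefore keep only some of the interacting pairs. Put $\eta_*=1/(4C_0)$. For a graph $\Gamma$ on an interval $B$ of indices, let $\eta_i^\Gamma=\sum_{j:\,ij\in\Gamma}\eta_{ij}$, and define
\begin{equation}\label{eq:F}
F(B)=\max\Big\{\sum_{ij\in\Gamma}\bar w_{ij}-2C_0\sum_{i\in B}(\eta_i^\Gamma)^2\ :\ \max_{i\in B}\eta_i^\Gamma\le\eta_*\Big\},\qquad F=F(\{1,\dots,n\}).
\end{equation}
Testing with the complete graph on $\{i:\eta_i\le\eta_*\}$ shows that
\begin{equation}\label{eq:FJ}
J-C\sum_i\eta_i^2\le F\le J.
\end{equation}

\begin{lemma}\label{lem:F}
Let $1\le n\le K$. For a sufficiently large $C$ and all $0\le\lambda\le(\eps L^C\sqrt n)^{-1}$,
\[
\E_0\,e^{\lambda(\kappa_1n-\sum_i\bar\sigma_i)}\le C,\qquad\E_0\,e^{\lambda(\kappa_2n-F)}\le C.
\]
\end{lemma}
\begin{proof}
The $\bar\sigma_i$ are independent, lie in $[0,b]$, and have mean $\kappa_1$. Hoeffding's lemma gives the first bound.

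For the second bound we begin with the mean of $F$. We have $\sup_x\E_xg(x_j)\le L^Cj^{-3/2}$, and the same holds for $g^2$. By the Markov property, $\E_0(\sum_{j\ge1}g(x_j))^2\le L^C$, and so
\begin{equation}\label{eq:means}
\E_0\eta_i^2\le\eps^2L^C,\qquad0\le\kappa_2n-\E_0J=\sum_{j\ge1}(j\wedge n)\,\E_0w(s_1,s_{1+j})\le\eps L^C\sqrt n.
\end{equation}
Since $\eps\sqrt n\le1$, it follows from~\eqref{eq:FJ} that $\E_0F\ge\kappa_2n-\eps L^C\sqrt n$.

Now split $\{1,\dots,n\}$ repeatedly into nearly equal halves. After at most $CL$ generations we reach singletons, on which $F$ vanishes. When $B$ splits into $B'$ and $B''$, put $Y_B=F(B)-F(B')-F(B'')$. Then $F=\sum_BY_B$ and
\[
0\le Y_B\le\sum_{i\in B',\,j\in B''}\eta_{ij}.
\]
For the first inequality, take the union of optimal graphs on $B'$ and $B''$. For the second, restrict an optimal graph on $B$ to the two halves.

Let $X,X'$ be the independent walks obtained by following the skeleton backwards and forwards from the point between $B'$ and $B''$. Then $Y_B\le2\eps\sum g(X_i-X_j')$, where the sum is over $0\le i,j\le|B|$ with $(i,j)\ne(0,0)$. For two such pairs $(i,j)$ and $(k,l)$, put $t=i\wedge k+j\wedge l$, $t_1=|i-k|$ and $t_2=|j-l|$. We claim that
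\[
\E\,g(X_i-X_j')\,g(X_k-X_l')\le L^C(1+t)^{-3/2}(1+t_1+t_2)^{-3/2}.
\]
If the pairs are ordered coordinatewise, this follows from independence of increments. Otherwise $t_1,t_2\ge1$. In each coordinate, the two Gaussian arguments then have a covariance matrix of determinant $4(tt_1+tt_2+t_1t_2)\ge(4t+2)(t_1+t_2)$, and we bound their joint density by its maximum. Summing the claim gives $\E_0Y_B^2\le\eps^2L^C|B|$.

A nonnegative random variable $Y$ satisfies $\log\E e^{-\lambda(Y-\E Y)}\le\lambda^2\E Y^2/2$ for all $\lambda\ge0$. The $Y_B$ of one generation are independent, because they depend on disjoint sets of increments. H\"older's inequality over the generations now gives $\log\E_0e^{-\lambda(F-\E_0F)}\le\lambda^2\eps^2L^Cn$, and the lemma follows.
\end{proof}

\begin{claim}\label{claim:loops}
For $1\le n\le K$ we have $\E^n_{0,0}\,\eta_i^2\le\eps^2L^C$ and
\[
\E^n_{0,0}\Big[\Big(\sum_i\bar\sigma_i-\kappa_1n\Big)_++(J-\kappa_2n)_+\Big]\le\eps L^C\sqrt n.
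\]
\end{claim}
\begin{proof}
The case $n=1$ is trivial, so let $n\ge2$. For the first bound, root the loop at $x_{i-1}$ or $x_i$, split the corresponding sum into its forward and backward halves, and use~\eqref{eq:halves} together with the proof of~\eqref{eq:means}.

The second bound holds with $\E_0$ in place of $\E^n_{0,0}$. For the $\bar\sigma_i$ this is a variance computation. For $J$ we use $\E_0J\le\kappa_2n$, then~\eqref{eq:FJ}, and then Lemma~\ref{lem:F}:
\[
\E_0(J-\kappa_2n)_+\le\E_0(\kappa_2n-J)_+\le\E_0(\kappa_2n-F)_+\le\eps L^C\sqrt n.
\]
Split the loop into arcs of $\lfloor n/2\rfloor$ and $\lceil n/2\rceil$ strands, and apply~\eqref{eq:halves} to each. This leaves the pairs in $J$ with one strand in each arc. There are at most $Cj$ such pairs at cyclic distance $j$, and each has mean at most $\eps L^Cj^{-3/2}$. Their total is at most $\eps L^C\sqrt n$.
\end{proof}

\section{The density of loops}\label{sec:lower}
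\begin{proof}[Proof of Lemma~\ref{lem:lower}]
Let $\omega$ be a loop of duration $n\le K$. If all of its strands are regular, Claim~\ref{claim:interpolation} and tameness give
\begin{equation}\label{eq:Thetalower}
\Theta_\psi(\omega)\ge e^{-m^2n}\prod_{l=1}^ne^{-\sigma(s_l)}.
\end{equation}
Fix the skeleton and let $r_l=1-\Es\chi(s_l)$. Suppose for now that $\eta_l\le1/200$ and $r_l\le1/4$ for all $l$. Apply Lemma~\ref{lem:local} with $f_l=\chi(s_l)e^{-\sigma(s_l)}$, $w_{ij}=w(s_i,s_j)$ and $y=0$. Since $\Es f_l\ge1-r_l-\bar\sigma_l$, part (b) gives
\[
\log Z\ge-\sum_l\bar\sigma_l-J-C\sum_l(\eta_l^2+r_l+b^2).
\]
Let $f\ge0$ vanish on irregular strands. All strands are regular under $\langle\cdot\rangle$, so part (a) gives
\[
\Big\langle f(s_1)\prod_{l\ge2}\psi(s_l)\Big\rangle\ge\langle f(s_1)\rangle-\sum_{l\ge2}\big\langle f(s_1)(1-\psi(s_l))\big\rangle\ge\Es f(s_1)\Big(1-b-12\eta_1-C_0\sum_ld_l\Big).
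\]
Combine these bounds with~\eqref{eq:Thetalower} and~\eqref{eq:mu}. We obtain
\begin{equation}\label{eq:looplower}
e^{\mu n}\,\Es\Big[f(s_1)\prod_{l\ge2}\psi(s_l)\,\Pi(\omega)\Theta_\psi(\omega)\Big]\ge\Es f(s_1)\Big(1-\cE-C\Big(1\wedge\sum_ld_l\Big)\Big),
\end{equation}
where
\[
\cE=2m^2n+b+\Big(\sum_l\bar\sigma_l-\kappa_1n\Big)_++(J-\kappa_2n)_++C\sum_l(\eta_l^2+r_l+b^2)+C\Big(\sum_l\eta_l^2\Big)^{1/2}.
\]
If our assumption on the skeleton fails, then $\cE\ge1$ and~\eqref{eq:looplower} holds trivially. The function $\cE$ is invariant under translations and cyclic shifts. By Claim~\ref{claim:loops}, $\E^n_{0,0}\cE\le2m^2n+\eps L^C\sqrt n$. Therefore
\begin{equation}\label{eq:errorsum}
\sum_{n\le K}p_n(0)\,\E^n_{0,0}\cE+\sum_{n>K}p_n(0)\le Cm^2\sqrt K+\eps L^C+Cm\le Cm.
\end{equation}

Now let $f\le w(s,\cdot)$. Integrate~\eqref{eq:looplower} over skeletons and sum over $n\le K$. In the error terms, and in the terms $n>K$ of $\cM(f)$, use
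\[
\Es f(s_1)\le\eps\big[g(s(0)-x_0)+g(s(1)-x_1)\big].
\]
For the second summand, move the root of the loop to $x_1$. The first assertion then follows from~\eqref{eq:errorsum} and the definition of $D_\psi$.

For the second assertion take $f=\chi\psi$, for which $\Es f(s_1)=1-r_1-d_1$. Integrate~\eqref{eq:looplower} against $\W^n_{z,z}$, sum over $n\le K$, and use~\eqref{eq:errorsum}.
\end{proof}

\section{Large fields: crowded paths and strong obstacles}\label{sec:large}
A path meets fewer loops than usual where it is crowded, since its own strands have removed them, and also where the obstacle is strong. We bound these two effects, and then prove Lemma~\ref{lem:upper}.

\subsection{Crowding}
For a skeleton $x_0,\dots,x_n$ put $S=\sum_{i,j=0}^n(1+|x_i-x_j|)^{-2}$.

\begin{claim}\label{claim:crowding}
For $1\le n\le K$ we have $\E_0\exp(cS/(nL))\le2$.
\end{claim}
\begin{proof}
This is Khas'minskii's argument~\cite{Khas}. We have $\sup_x\E_x\sum_{j=0}^n(1+|x_j|)^{-2}\le CL$. By the Markov property, $S_i=\sum_{j\ge i}(1+|x_j-x_i|)^{-2}$ has $r$th moment at most $r!\,(CL)^r$. So $\E_0e^{cS_i/L}\le2$. Since $S\le2\sum_iS_i$, Jensen's inequality gives the claim.
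\end{proof}

\subsection{An obstacle that removes loops also kills paths}
Fix an obstacle $\ph$. Let $P_+$ be the operator with kernel $P_+(x,y)=\int\ph\,\dd\W^1_{x,y}$, and let $P_-$ be its transpose. Then $Q^\pm_j=1-P_\pm^j1$ is the probability of being killed by $\ph$ within $j$ steps, forwards or backwards in time. Put
\[
V^\pm=\sum_{j\le K}j^{-3/2}\,g*Q_j^\pm,\qquad q_i=1-\Es\,\ph(s_i).
\]

\begin{lemma}\label{lem:obstacle}
We have $g*D_\ph\le C(V^++V^-)$. Moreover, for $1\le n\le K$, a sufficiently large $C$, and $0\le\alpha\le(L^C\sqrt n)^{-1}$,
\[
\sup_x\E_x\Big[\prod_{i=1}^n(1-q_i)\,\exp\Big(\alpha\sum_{i=0}^nV^+(x_i)\Big)\Big]\le C.
\]
The same bound holds with $V^-$ when the path is a Brownian motion run backwards from a fixed point $x_n$.
\end{lemma}
\begin{proof}
For a loop $\omega$ of duration $j$,
\[
1\wedge\sum_ld_l\le2\Big(1-\prod_l(1-q_l)\Big)=2\,\Es[1-\ph(\omega)].
\]
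Cut the loop at time $j/2$. If $j$ is odd, use the functions $\ph',\ph''$ of Definition~\ref{def:obstacle} on the middle strand. Then $1-\ph(\omega)$ is at most the sum of the killing probabilities of the two halves. By~\eqref{eq:halves} and $\ph',\ph''\ge\ph$, their means are at most $CQ_j^+(z)$ and $CQ_j^-(z)$, where $z$ is the root. This proves the first assertion.

For the second assertion we omit the index $+$. The term $i=0$ and the terms $j>n$ of $V^+$ contribute at most $\alpha L^C\sqrt n\le1$ to the exponent. It remains to treat
\[
U=\alpha\sum_{j\le n}j^{-3/2}g*Q_j,\qquad0\le U\le1.
\]
Let $j_0=\lceil L^2\rceil$. Since $g$ is supported in a ball of radius $3L$, we have $p_1*g\le L^Cp_{j_0}$. Since $P(x,y)\le p_1(x-y)$, we also have $p_{j_0}*Q_j\le Q_{j+j_0}$. Hence, with $\alpha'=\alpha L^C$,
\[
p_1*U\le\alpha'\sum_{j\le n}j^{-3/2}Q_{j+j_0}.
\]
Define
\[
h=1+4\alpha'\sum_{j\le n}j^{-3/2}\sum_{0\le i<j+j_0}P^i1.
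\]
Then $1\le h\le1+C\alpha'j_0\sqrt n\le2$. The inner sum telescopes under $1-P$, and so
\[
h-Ph\ge4\alpha'\sum_{j\le n}j^{-3/2}Q_{j+j_0}\ge4\,p_1*U.
\]
As $e^U\le1+2U$, it follows that $P(e^Uh)\le Ph+4\,p_1*U\le h$. Iterating,
\[
\E_x\prod_{i=1}^n(1-q_i)e^{U(x_i)}=(Pe^U)^n1(x)\le h(x)\le2.
\]
The proof for $V^-$ is the same, with $P_-$ in place of $P_+$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:upper}}
For $k\le2$ it suffices to use $\cW_\ph\le1$. For $k\ge3$, delete the first and last strands, which can only increase $\cW_\ph$. Relabel the remaining path as $\omega=(s_1,\dots,s_n)$, where $n=k-2$, and fix its skeleton $x_0,\dots,x_n$.

\emph{Step 1: removing the large fields.} Let $M_i=\#\{1\le j\le n:|x_j-x_i|\le6L\}$, and set
\[
I=\{i:q_i\le1/4\},\qquad I^*=\{i\in I:bM_i\le1\}.
\]
Let $\omega^*$ consist of the regular strands with index in $I^*$. Let $\Gamma$ be an optimal graph for $F$ in~\eqref{eq:F}, and let $\Gamma_I$ be its restriction to $I$. By monotonicity,
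\begin{equation}\label{eq:drop}
\cW_\ph(\omega)\le\prod_{i=1}^n\ph(s_i)\prod_{ij\in\Gamma_I}\big(1-w(s_i,s_j)\big)\;\Theta_\ph(\omega^*).
\end{equation}
Below, $\mathsf E$ denotes any nonnegative function of the skeleton that satisfies
\[
\mathsf E\le\eps L^Cmn+\eps^2L^CS+C\eps\sum_{i=0}^n(g*D_\ph)(x_i).
\]
Examples are $b^2n$ and $b\,|I\setminus I^*|$, since the latter is at most $b^2\sum_iM_i\le\eps^2L^CS$.

\emph{Step 2: the penalty from the loops.} Apply Claim~\ref{claim:interpolation} to $\omega^*$. Every obstacle $\psi=\ph_{i,t}$ that occurs is tame, and it satisfies
\[
\chi(1-\psi)\le\chi(1-\ph)+\sum_{j=1}^nw(s_j,\cdot).
\]
Let $\mathsf G=\sum_{l\ge1}p_l$, so that $\mathsf G(x)\le C/(1+|x|)$. Under $\sum_l\W^l_{z,z}$, the skeleton points of a loop have intensity $\rho_c\delta_z+\mathsf G(\cdot-z)^2$. So Claim~\ref{claim:collision} gives
\[
D_\psi(z)\le D_\ph(z)+2\eps\sum_{j=0}^n\big(\rho_c\,g+g*\mathsf G^2\big)(x_j-z).
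\]
Since $g*g\le\|g\|_2^2$ and $g$ is supported in a ball of radius $3L$, we deduce that
\[
(g*D_\psi)(x)\le(g*D_\ph)(x)+\eps L^C\sum_{j=0}^n(1+|x-x_j|)^{-2}.
\]
Now use Lemma~\ref{lem:lower} with $f=\ph_{i,0}\,w(s_i,\cdot)$. Setting
\[
\sigma_\ph(s)=\cM\big(\ph\,w(s,\cdot)\big),\qquad y_{ij}=\one_{\{i,j\in I^*\}}\,\cM\big(w(s_i,\cdot)\,w(s_j,\cdot)\big),
\]
we have $\cM(f)\ge\sigma_\ph(s_i)-\sum_{j<i}y_{ij}$. Both $\sigma_\ph$ and $y_{ij}$ vanish on irregular strands. Therefore
\begin{equation}\label{eq:Thetaupper}
\log\Theta_\ph(\omega^*)\le-\sum_{i\in I^*}\sigma_\ph(s_i)+\sum_{i<j}y_{ij}+\mathsf E.
\end{equation}

We need the means of these terms. Apply Claim~\ref{claim:collision} with the strand integrated by $\cM$ held fixed. Together with Cauchy--Schwarz, it gives
\[
y_{ij}\le b\,\one_{\{|x_i-x_j|\le6L\}},\qquad\Es\,y_{ij}\le4\rho_c\eps^2\|g\|_2^2\,\one_{\{|x_i-x_j|\le6L\}}.
\]
Thus $\sum_j\sup y_{ij}\le1$, by the definition of $I^*$, and $\sum_{i<j}\Es\,y_{ij}\le\mathsf E$. In the same way, treating loops of duration at most $K$ and greater than $K$ separately,
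\begin{equation}\label{eq:shadow}
\bar\sigma_i-\Es\,\sigma_\ph(s_i)\le\eps\big[(g*D_\ph)(x_{i-1})+(g*D_\ph)(x_i)\big]+\eps L^Cm.
\end{equation}

\emph{Step 3: averaging over the strands.} Insert~\eqref{eq:Thetaupper} into~\eqref{eq:drop}. A strand with $i\notin I$ now appears only through $\ph(s_i)$, which has mean $1-q_i$. To the other strands apply Lemma~\ref{lem:local}, with $w_{ij}=\one_{\{ij\in\Gamma_I\}}w(s_i,s_j)$, with $\eta_i^\Gamma$ in the role of $\eta_i$, and with
\[
f_i=\ph(s_i)\exp\big(-\one_{\{i\in I^*\}}\sigma_\ph(s_i)\big).
\]
The hypotheses hold, since $e_i\le q_i+b\le1/2$. For $i\in I^*$ we have $\Es f_i\le1-q_i-\Es\sigma_\ph(s_i)+bq_i+b^2$. Hence, by~\eqref{eq:shadow},
\[
\sum_{i\in I}\log\Es f_i\le\sum_{i\in I}\big(\log(1-q_i)-\bar\sigma_i+2bq_i\big)+\mathsf E.
\]
Since $C_0\eta_*=1/4$, the error in Lemma~\ref{lem:local}(b) is at most $2C_0\sum_i(\eta_i^\Gamma)^2+\frac14\sum_{i\in I}q_i+\mathsf E$. Next we restore the indices $i\notin I$ in the sums of $\bar\sigma_i$ and of $\bar w_{ij}$. Each such index costs at most $b+\eta_*\le q_i/2$. In total, every index carries an error of at most $q_i/2\le-\frac12\log(1-q_i)$, and we arrive at
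\[
\log\Es\,\cW_\ph(\omega)\le\frac12\sum_{i=1}^n\log(1-q_i)-\sum_{i=1}^n\bar\sigma_i-F+\mathsf E.
\]
Now use~\eqref{eq:mu}, the bound $\eps L^Cm\le m^2/2$, and the first assertion of Lemma~\ref{lem:obstacle}. They give
\begin{equation}\label{eq:five}
e^{\mu k}\,\Es\,\cW_\ph(\omega)\le\exp\Big(-\frac{m^2k}2+\eps L^C+X_1+X_2+X_3+X_++X_-\Big),
\end{equation}
where
\begin{gather*}
X_1=\kappa_1n-\sum_i\bar\sigma_i,\qquad X_2=\kappa_2n-F,\qquad X_3=\eps^2L^CS,\\
X_\pm=\frac14\sum_{i=1}^n\log(1-q_i)+C\eps\sum_{i=0}^nV^\pm(x_i).
\end{gather*}

\emph{Step 4: averaging over the skeleton.} Take $\lambda=(\eps L^C\sqrt k)^{-1}$ with $C$ large. By the choice of $A_0$ we have $\lambda\ge5$. Let $X$ be any of the five variables in~\eqref{eq:five}. By Lemma~\ref{lem:F}, Claim~\ref{claim:crowding} and Lemma~\ref{lem:obstacle}, the mean of $e^{\lambda X}$ is at most $C$. For $X_-$ the mean is taken under Brownian motion run backwards from $y$, and for the other four under Brownian motion started at $x$. For $X_3$ we used $\eps\sqrt k\le1$.

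Recall that $x_0,\dots,x_n$ are the positions of the original path at times $1,\dots,k-1$. Under $\E^k_{x,y}$, their density with respect to either of these two Brownian motions is at most
\[
\frac{p_1(0)}{p_k(x-y)}=k^{3/2}e^{|x-y|^2/4k}.
\]
By H\"older's inequality,
\[
\E^k_{x,y}\,e^{X_1+X_2+X_3+X_++X_-}\le\Big(Ck^{3/2}e^{|x-y|^2/4k}\Big)^{5/\lambda}.
\]
Since $\log k\le2L$, this bound and~\eqref{eq:five} prove the lemma.\qed

\section{The Hartree--Fock constant}\label{sec:HF}
Only Lemma~\ref{lem:HF} is left. Given their endpoints, the difference of two strands is a bridge with generator $2\Delta$, say from $x$ to $y$. Let $\bar u(x,y)$ be the mean of $u$ for this bridge, and put
\[
\ell(x,y)=\int_0^1p_{2t}(x)\,p_{2-2t}(y)\,\dd t,\qquad r=\eps^{1/8}.
\]

\begin{claim}\label{claim:scattering}
If $|x|,|y|\ge r$, then $|p_2(x-y)\,\bar u(x,y)-8\pi a\,\ell(x,y)|\le C\eps^{9/8}$.
\end{claim}
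\begin{proof}
By monotone approximation we may assume that $v$ is bounded. Let $\xi$ be the scattering solution, so that $2\Delta\xi=v\xi$, $0\le\xi\le1$, and $\xi(z)=1-a/|z|$ for $|z|>\eps$. Then $\int v\xi=8\pi a$ and $\int_0^\infty p_{2\tau}*(v\xi)\,\dd\tau=1-\xi$. The function
\[
\Psi(t,z)=p_{2t}(z-y)-e^{t(2\Delta-v)}(z,y)
\]
solves $(\partial_t-2\Delta+v)\Psi=v\,p_{2t}(\cdot-y)$ with zero initial data, and $\Psi(1,x)=p_2(x-y)\bar u(x,y)$.

Let $\Phi(t)=p_{2t}(y)$ for $t>0$ and $\Phi(t)=0$ otherwise, so that $|\Phi|+|\Phi'|\le Cr^{-5}$. Define
\[
\widetilde\Psi(t,z)=\int_0^\infty\big(p_{2\tau}*(v\xi)\big)(z)\,\Phi(t-\tau)\,\dd\tau.
\]
Then $(\partial_t-2\Delta)\widetilde\Psi=v\xi\Phi$, and
\[
|\widetilde\Psi-(1-\xi)\Phi|\le C\eps r^{-5}\int_0^\infty\tau^{-3/2}(\tau\wedge1)\,\dd\tau\le C\eps r^{-5}.
\]
Also $|p_{2t}(z-y)-\Phi(t)|\le C\eps r^{-4}$ on the support of $v$. Hence $|(\partial_t-2\Delta+v)(\Psi-\widetilde\Psi)|\le C\eps r^{-5}v$. By the Feynman--Kac formula, $|\Psi-\widetilde\Psi|(1,x)$ is at most $C\eps r^{-5}$ times the probability of hitting the support of $v$ from $x$. That probability is at most $\eps/r$. Finally, $|\widetilde\Psi(1,x)-8\pi a\ell(x,y)|\le C\eps^2r^{-7}$, because $\Phi\le Cr^{-3}$ and $|\nabla p_{2\tau}|\le Cr^{-4}$ within distance $\eps$ of $x$.
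\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:HF}]
Each $\kappa_i$ is a sum over $n\ge1$ of integrals of $w(s,s')$. For $\kappa_1$, the strand $s$ is a Brownian motion and $s'$ is the first strand under $\int\dd z\,\W^n_{z,z}$. For $\kappa_2$, they are the strands $s_1$ and $s_{1+n}$ of one Brownian motion. In both cases $(x,y)=(s(0)-s'(0),s(1)-s'(1))$ has a density $\pi_n$ that satisfies
\[
\pi_n(x,y)\le Cn^{-3/2}p_2(x-y),\qquad\iint\frac{\pi_n(x,y)\,\ell(x,y)}{p_2(x-y)}\,\dd x\,\dd y=p_n(0).
\]
The inequality follows by writing out the Gaussian densities. The identity holds because $s(t)-s'(t)$ has density $p_n(0)$ at the origin for every $t$.

Let $\mathcal R=\{r\le|x|,|y|\le3L\}$. By Claim~\ref{claim:collision}, the complement of $\mathcal R$ contributes at most $\eps L^Cr^2n^{-3/2}$ to the integral of $w$. Moreover $\iint_{\mathcal R^c}\ell\le Cr^2$. On $\mathcal R$, replacing $w$ by $u$ changes the integral by at most $L^C\eps^{10}n^{-3/2}$, and Claim~\ref{claim:scattering} applies. So the $n$th term of $\kappa_i$ differs from $8\pi a\,p_n(0)$ by at most $\eps^{9/8}L^Cn^{-3/2}$. Summing over $n$ completes the proof.
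\end{proof}

\end{document}
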